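\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\pp}{\mathfrak p}
\newcommand{\lf}{\mathfrak l}
\newcommand{\ff}{\mathfrak f}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\spp}{\mathfrak{sp}}
\newcommand{\PP}{\mathfrak P}
\newcommand{\oo}{\mathcal O}
\newcommand{\GG}{\mathcal G_0}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\tY}{{}^{\mathsf{tw}}Y}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Spec}{Spec}
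\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}

\title[An orbit method for twisted Yangians]{An orbit method for twisted Yangians and quantisations of symmetric quotients of the affine grassmannian in all types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We establish an orbit method for the twisted Yangian of any symmetric pair $(\g,\kk)$ with $\g$ simple. Finite covers of finite-dimensional symplectic leaves in a symmetric quotient of the affine grassmannian correspond bijectively to quantised conical symplectic singularities which are finite over the twisted Yangian. Each such leaf thereby determines a completely prime primitive ideal. In particular, every leaf in a slice through the base point is quantised, with multiplicity one, by a quotient of the twisted Yangian.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
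\tableofcontents

\section{Introduction}

Slices to Schubert varieties in the affine grassmannian are quantised by quotients of shifted Yangians \cite{KWWY,BFN}. Bartlett, Prze\'zdziecki and Tappeiner \cite{BPT} and, independently, Lu, Wang and Weekes \cite{LWW} proposed an analogue for symmetric pairs, with twisted Yangians in place of Yangians. Their quotients are the images of explicit representations by difference operators, called GKLO representations. In type $\mathsf{AI}$ and without shift, \cite{BPT} shows that these quotients quantise the closures of the even symplectic leaves, up to nilpotents. In the quasi-split types $\mathsf{ADE}$, \cite{LWW} conjectures that they quantise a top-dimensional component of a fixed locus in a slice.

Behind both papers lies a general question: which symplectic leaves have a quantum counterpart, and how are the two matched? We answer it for the unshifted twisted Yangian of every symmetric pair. All finite-dimensional leaves have one, and the matching is an orbit method like that of Losev for semisimple Lie algebras \cite{Lo2}.

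\subsection*{Setup}
Let $\g$ be a complex simple Lie algebra with adjoint group $G$. Let $\theta\neq1$ be an involution of $\g$, with eigenspace decomposition $\g=\kk\oplus\pp$. Write $\GG\subset G[[z^{-1}]]$ for the first congruence subgroup, and put
\[
\vartheta(g)(z)=\theta(g(-z)),\qquad \tau(g)=\vartheta(g)^{-1},\qquad K_0=\GG^{\vartheta}.
\]
The symmetric quotient $M=K_0\backslash\GG$ is an infinite-dimensional Poisson affine space, graded by loop rotation. The twisted Yangian $\tY$ of $(\g,\kk)$ is a filtered algebra with $\gr\tY=\oo(M)$.

We identify $M$ with $\GG^\tau$. For a dominant coweight $\lambda$ let $\cW^\lambda=\GG\cap G[z]z^\lambda G[z]$. The connected components of $(\cW^\lambda)^\tau$ are symplectic leaves of $M$, and we call them the \emph{conical leaves}.

\subsection*{Poisson geometry}
A \emph{leaf cover} is a finite Poisson morphism $\psi\colon N\to M$, where $N$ is a normal, irreducible, generically symplectic affine Poisson variety. By Corollary~\ref{cor:leaves}, leaf covers are the affinisations of the connected finite \'etale covers of finite-dimensional symplectic leaves. For instance, the normalisation of the closure of such a leaf is a leaf cover. Below, degrees are allowed to be rational with bounded denominators.

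\begin{thm}\label{thmA}
Let $\psi\colon N\to M$ be a leaf cover. There is a unique filtration on $\oo(N)$ such that $X=\Spec\gr\oo(N)$ is a conical symplectic singularity, $\psi^*$ is filtered, and the induced morphism $\varphi\colon X\to M$ is finite. The image of $\varphi$ is the asymptotic cone of $\psi(N)$, and is the closure of a single conical leaf.
\end{thm}

\subsection*{The orbit method}
Borrowing a term from the theory of enveloping algebras, we define a \emph{Dixmier algebra} to be a filtered quantisation $A$ of a conical symplectic singularity, with a filtered homomorphism $\Phi\colon\tY\to A$ making $\gr A$ finite over $\oo(M)$. The following is our main result.

\begin{thm}\label{thmB}
For every symmetric pair there is a canonical bijection
\[
\{\text{leaf covers}\}/\!\cong\ \xrightarrow{\ \sim\ }\ \{\text{Dixmier algebras}\}/\!\cong,\qquad N\mapsto(A(N),\Phi_N).
\]
If $X$ and $\varphi$ are as in Theorem~\ref{thmA}, then $A(N)$ is the quantisation of $X$ with the same Namikawa parameter as $\oo(N)$, and $\gr\Phi_N=\varphi^*$. Moreover:
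\begin{enumerate}
\item $I(N)=\ker\Phi_N$ is a completely prime primitive ideal of $\tY$.
\item $\gr(\tY/I(N))$ is a finitely generated algebra. It is supported on $\varphi(X)$, with multiplicity at most the degree of $X\to\varphi(X)$.
\item The map $N\mapsto I(N)$ is injective on the leaf covers for which this degree is $1$.
\end{enumerate}
\end{thm}

\subsection*{Truncations}
For conical leaves we obtain truncated twisted Yangians of all types. To state the result we single out the pairs
\begin{equation}\label{eq:five}
\begin{gathered}
(\mathfrak{sl}_{2n},\spp_{2n}),\qquad(\so_{n+1},\so_n),\qquad(\spp_{2n},\spp_{2k}\oplus\spp_{2n-2k}),\\
(\mathsf E_6,\mathsf F_4),\qquad(\mathsf F_4,\so_9),
\end{gathered}
\end{equation}
where $n\geq2$ in the first family and $n\geq4$ in the second.

\begin{thm}\label{thmC}
Let $S$ be a conical leaf, and let $\varphi\colon X\to\overline S$ be the normalisation.
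\begin{enumerate}
\item Put $\tY^S=\tY/I(X)$. The scheme $\Spec\gr\tY^S$ has support $\overline S$ and is reduced along $S$. If $\overline S$ is normal, then $\gr\tY^S=\oo(\overline S)$.
\item Suppose that $\kk$ is semisimple and $(\g,\kk)$ is not in \eqref{eq:five}. Then every filtered quantisation of $X$ receives exactly one filtered homomorphism from $\tY$ lifting $\varphi^*$. Non-isomorphic quantisations give distinct kernels, and all the resulting quotients have the properties in \emph{(1)}. If $\overline S$ is normal, these kernels are exactly the ideals $I$ for which $\gr I$ is the ideal of $\overline S$.
\end{enumerate}
\end{thm}

Part (2) covers type $\mathsf{AI}$ for $\mathfrak{sl}_n$ with $n\geq3$, and all split pairs of exceptional type.

\subsection*{Idea of the proof}
The Poisson deformation and the quantisation of $X$ with a given parameter are two specialisations of one algebra over $\C[\hbar]$. This algebra has an anti-involution sending $\hbar$ to $-\hbar$, and the defining relations of $\tY$ can be written so that they are even in $\hbar$. Hence the error in quantising a Poisson map is divisible by $\hbar^2$, and the quotient is a function of very low degree. By the Garland--Lepowsky theorem this function has the weight of an affine Serre relation, which is too large for its degree. Two families of rank one lie exactly on the boundary of this estimate and need a further argument.

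\begin{rem}
The results \cite[Theorem~1.2]{BPT} and \cite[Theorem~C]{LWW} are the closest predecessors of Theorem~\ref{thmC}. Both use current presentations, and treat one distinguished component of a fixed locus. In type $\mathsf{AI}$ there are also quantisations through finite $W$-algebras \cite{LPTTW}, and for some quiver data there are homomorphisms to Coulomb branches \cite{SSX}. The orbits underlying the conical leaves are studied for all involutions in \cite{CY}.

Matching Poisson and quantum parameters is Losev's idea \cite{Lo2}; Topley related it to Dirac reduction \cite{To}. Losev degenerates coadjoint orbits by Lusztig--Spaltenstein induction, for which we substitute inversion of adjunction. Degenerations of germs of symplectic singularities are treated in \cite{XZ}. The weights of Serre relations were used by Lu \cite{Lu} to prove the PBW theorem for $\tY$. We apply them to functions on $X$.

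We do not treat shifted twisted Yangians, and we do not compare our ideals with kernels of GKLO representations. In particular, we make no claim about the generating set conjectured in \cite{BPT}.
\end{rem}

\section{Notation}

\subsection{Gradings and filtrations}
Gradings and filtrations are indexed by $\frac1m\Z_{\geq0}$ for some $m\geq1$. Poisson brackets and commutators lower degree by $1$. A \emph{conical symplectic singularity} is an affine variety $X$ with symplectic singularities \cite{Be} such that $\oo(X)$ is graded in this sense and $\oo(X)_0=\C$. Its filtered Poisson deformations and filtered quantisations come with an identification of the associated graded algebra with $\oo(X)$. Rees algebras are taken over $\C[s^{1/m}]$, with $\deg s=1$. In an algebra which is flat over $\C[\hbar]$ and commutative modulo $\hbar$, we write $\{a,b\}=\hbar^{-1}[a,b]$.

\subsection{Deformations of symplectic singularities}
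Let $X$ be a conical symplectic singularity, with Namikawa space $\PP$ and Namikawa Weyl group $W$. Put $\Lambda=\oo(\PP/W)$, with $\PP^*$ and $\hbar$ in degree $1$.

\begin{thm}[Namikawa, Losev]\label{thm:NL}
There is a graded $\Lambda[\hbar]$-algebra $\cD$, free over $\Lambda[\hbar]$ and commutative modulo $\hbar$, with $\cD/(\Lambda_{>0},\hbar)=\oo(X)$ as a Poisson algebra. It is functorial for graded Poisson isomorphisms of $X$, and the following hold.
\begin{enumerate}
\item For $t\in\PP/W$ and $i\in\{0,1\}$ let $A^i_t$ be the specialisation of $\cD$ at $t$ and $\hbar=i$. Every filtered Poisson deformation of $X$ is isomorphic to exactly one $A^0_t$. Every filtered quantisation is isomorphic to exactly one $A^1_t$.
\item $\cD$ has a graded $\Lambda$-linear anti-involution $\varepsilon$ with $\varepsilon(\hbar)=-\hbar$, which is the identity modulo $\hbar$.
\item Every Poisson derivation of $\oo(X)$ is Hamiltonian.
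\end{enumerate}
\end{thm}

For (1) and functoriality see \cite{Na} and \cite[\S\S2--3]{Lo2}. For (3) see \cite[\S2.5]{Lo2} or \cite[\S2.4]{ESt}. Part (2), over $\PP$, is the evenness of the canonical quantisation \cite[\S2.3]{Lo1}. Two such anti-involutions differ by an automorphism whose leading term consists of Poisson derivations of degree at most $-1$, and these vanish by (3). So $\varepsilon$ is unique, commutes with $W$, and descends to $\PP/W$.

Fix $t\in\PP/W$. Put $\cA=\cD\otimes_\Lambda\C[s^{1/m}]$, where a homogeneous $a\in\Lambda$ acts by $a(t)s^{\deg a}$. The space $\cA^+$ of $\varepsilon$-invariants is closed under $\{\,,\}$ and under symmetrised products. Set
\[
\kappa_0=\hbar^2,\qquad\kappa_1=\hbar^2-s^2.
\]

\begin{lem}\label{lem:plus}
Let $i\in\{0,1\}$.
\begin{enumerate}
\item Setting $s^{1/m}=1$ and $\hbar=i$ identifies $\cA^+_e/\kappa_i\cA^+_{e-2}$ with $F_eA^i_t$.
\item Let $U$ be the group of automorphisms of $\cA$ generated by the $\exp\{a,-\}$, with $a\in s^{1/m}\cA^+$ of degree $1$. Then $U$ commutes with $\varepsilon$, and surjects onto the automorphism group of the deformation $A^i_t$.
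\end{enumerate}
\end{lem}

\begin{proof}
Lift a homogeneous basis of $\oo(X)$ to $\cA^+$. The lifts form a basis of $\cA$ over $\C[s^{1/m},\hbar]$, and hence of $\cA^+$ over $\C[s^{1/m},\hbar^2]$. This gives (1).

If $\sigma\neq1$ is an automorphism of the deformation $A^i_t$, the leading term of $\sigma-1$ is a Poisson derivation of negative degree. It is therefore the bracket with a function of degree less than $1$, and can be removed by a generator of $U$. Repeating this reduces $\sigma$ to the identity, because there are no Poisson derivations of degree at most $-1$.
\end{proof}

\section{Leaves of the symmetric quotient}

\subsection{Conical leaves}
The Poisson structure on $\GG$ comes from the Manin triple $(\g((z^{-1})),\g[z],z^{-1}\g[[z^{-1}]])$. Concretely, $\GG$ is open in $G((z^{-1}))/G[z]$, and right translation identifies $T_g^*\GG$ with $\g[z]$. Up to sign, the Poisson tensor sends $x\in\g[z]$ to the vector field of its left action. The annihilator of $\Lie K_0$ in $\g[z]$ is
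\[
\lf=\g[z]^\vartheta=\kk\oplus z\pp\oplus z^2\kk\oplus\cdots,
\]
and this is the cotangent Lie algebra of $M$ at the base point. We write $\lf_r$ for its part of degree $r$ in $z$. The corresponding functions on $M$ have degree $r+1$.

The involution $\tau$ is Poisson. The map $K_0g\mapsto\tau(g)g$ identifies $M$ with $\GG^\tau$, equipped with twice the Dirac bracket \cite[Theorem~A]{LWW}. The $\cW^\lambda$ are symplectic leaves of $\GG$, and their closures have symplectic singularities \cite[Theorems~2.5 and~2.7]{KWWY}. By \cite[Proposition~5.26]{LGPV}, the components of $(\cW^\lambda)^\tau$ are leaves of $M$. Their symplectic forms are restricted from $\cW^\lambda$, up to a scalar.

\begin{lem}\label{lem:conical}
The normalisation $X$ of the closure of a conical leaf $S\subset\cW^\lambda$ is a conical symplectic singularity, and $\oo(X)=\oo(S)$.
\end{lem}

\begin{proof}
The boundary of $S$ is a finite union of leaves, so it has codimension at least $2$. Thus $\oo(X)=\oo(S)$, and the form on $S$ extends to a symplectic form on $X^{\rm reg}$. Take a resolution of $\overline{\cW^\lambda}$ which is an isomorphism over $\cW^\lambda$, and then resolve the strict transform of $\overline S$. The result is a resolution of $X$ on which the form is regular.
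\end{proof}

\subsection{Finite-dimensional leaves}
For a monic even polynomial $f$, let $M_f\subset\GG^\tau$ be the closed subscheme on which $f(z)\Ad(g)$ is polynomial in $z$. It has finite type. The same condition defines a subscheme of $\GG$ which is stable under $\tau$ and under the vector fields of $\g[z]$. Hence $M_f$ is Poisson. When $f=z^n$, the set $M_f$ is a finite union of conical leaves.

\begin{lem}\label{lem:rational}
Every point at which the Poisson tensor of $M$ has finite rank lies in some $M_f$. The image of a leaf cover is contained in some $M_f$.
\end{lem}

\begin{proof}
Let $K_0g$ be such a point. A covector $x\in\lf$ lies in the kernel of the tensor exactly when $\xi=\Ad(g^{-1})(x+y)$ lies in $\g[z]$ for some $y\in\Lie K_0$. As $\vartheta$ fixes $x+y$, we then have
\[
\Ad(\tau(g)g)\,\xi=\vartheta(\xi)\in\g[z].
\]
The elements $x$ and $\xi$ have the same leading term. Since the kernel has finite codimension in $\lf$, these $\xi$ span $\g\otimes\C(z)$ over $\C(z)$. So $\Ad(\tau(g)g)$ is rational, which proves the first claim.

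The image $Z$ of a leaf cover is irreducible and generically symplectic. Some $M_f$ contains a point of its open leaf. As $M_f$ is Poisson, it contains $Z$.
\end{proof}

\subsection{Asymptotic cones}

\begin{pro}\label{pro:cone}
Let $N$ be a normal irreducible affine Poisson variety, and let $\psi\colon N\to M_f$ be a finite Poisson morphism. Then $N$ is symplectic outside a closed subset of codimension at least $2$, and the conclusions of Theorem~\ref{thmA} hold.
\end{pro}

\begin{proof}
Put $Z=\psi(N)$, and let $R_0$ be the Rees algebra of the quotient filtration on $\oo(Z)$. If $\deg f=n$, the top-degree parts of the equations of $M_f$ are the equations of $M_{z^n}$. Hence $R_0$ is finitely generated, and the asymptotic cone $\Spec R_0/(s)$ lies in $M_{z^n}$.

\emph{Step 1: the family.}
Let $R'$ and $R$ be the integral closures of $R_0[s^{1/m}]$ in $\C(Z)(s^{1/m})$ and $\C(N)(s^{1/m})$. By Abhyankar's lemma we may choose $m$ so that the divisors $s^{1/m}=0$ in both spectra are generically reduced. By normality they are then reduced. The algebra $R$ is non-negatively graded, its degree zero part is $\C$, and $R[s^{-1}]=\oo(N)[s^{\pm1/m}]$. So $R$ is the Rees algebra of a filtration on $\oo(N)$. Put $\cN=\Spec R$ and $D=\Spec R/(s^{1/m})$.

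The algebra $R'$ is Poisson by \cite{Kal}. At the generic points of $D$ the extension $R'\subset R$ is \'etale, since $s^{1/m}$ is a uniformiser on both sides. The bracket on $R[s^{-1}]$ is therefore regular in codimension one on $\cN$, and so it preserves $R$. We obtain a finite graded Poisson morphism $\varphi\colon D\to M$, whose image is the asymptotic cone of $Z$.

\emph{Step 2: the symplectic locus.}
An irreducible Poisson subvariety of $D$ is finite over an irreducible Poisson subvariety of $M_{z^n}$, that is, over the closure of a conical leaf. It is thus generically symplectic, and has even dimension. Let $D^\circ\subset D$ be the open set where $D$ is smooth and symplectic. The components of $D$ and of $D\setminus D^\circ$ are Poisson subvarieties. Hence $D\setminus D^\circ$ has codimension at least $2$ in $D$.

Let $\cN^\circ\supset D^\circ$ be the open set where the function $s^{1/m}$ is smooth with symplectic fibres. Each component of its complement is conical, and so meets $D$. It follows that the complement has codimension at least $2$ in $\cN$. This gives the first assertion. It also shows that the canonical divisor of $\cN$ is trivial, by means of the relative volume form.

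\emph{Step 3: normality.}
Each component of the normalisation $D^\nu$ is finite over one of the varieties in Lemma~\ref{lem:conical}. Its symplectic form is pulled back from there, and so extends to a resolution. Thus $D^\nu$ has symplectic singularities, and in particular it is klt \cite{Be}. The divisor $K_\cN+D$ is Cartier. The different on $D^\nu$ is zero, because $\cN$ and $D$ are smooth along $D^\circ$.

By inversion of adjunction \cite[Theorem~4.9]{Ko}, the pair $(\cN,D)$ is plt near $D$. Hence $D$ is normal \cite[Proposition~5.51]{KM}. Being conical it is connected, and so irreducible. Therefore $X=D$ is a conical symplectic singularity, and its image is the closure of one conical leaf.

\emph{Step 4: uniqueness.}
For any filtration as in Theorem~\ref{thmA}, the Rees algebra is normal. It is finite over $R_0[s^{1/m}]$ by the graded Nakayama lemma. After passing to a common $m$ it therefore equals $R$.
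\end{proof}

Theorem~\ref{thmA} follows from this and Lemma~\ref{lem:rational}.

\begin{cor}\label{cor:leaves}
Each $M_f$ is a finite union of locally closed symplectic leaves. The leaf covers are the varieties $\Spec\oo(\Sigma')$, where $\Sigma'$ is a connected finite \'etale cover of such a leaf $\Sigma$.
\end{cor}

\begin{proof}
Apply Proposition~\ref{pro:cone} to normalisations. It shows that every irreducible Poisson subvariety of $M_f$ is generically symplectic. Noetherian induction gives the first claim, and shows that $\overline\Sigma\setminus\Sigma$ has codimension at least $2$. So $\oo(\Sigma')$ is the integral closure of $\oo(\overline\Sigma)$ in $\C(\Sigma')$, and defines a leaf cover.

Conversely, a Poisson map between symplectic manifolds of the same dimension is \'etale. A leaf cover is thus \'etale in codimension one over the open leaf of its image. By purity it is \'etale over the whole of this leaf.
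\end{proof}

\section{Twisted Yangians}

\subsection{The canonical filtration}
Let $Y(\g)$ be the Yangian in Drinfeld's presentation \cite{Dr}, with generators $x$ and $J(x)$ for $x\in\g$. Let $C_\kk\in U(\kk)$ be the Casimir element of the restricted invariant form. Following \cite{Mac,BR}, the twisted Yangian $\tY\subset Y(\g)$ is the subalgebra generated by $\kk$ and the elements
\[
b(y)=J(y)-\tfrac14[y,C_\kk],\qquad y\in\pp.
\]
The canonical filtration of $Y(\g)$, whose associated graded algebra is $\oo(\GG)$ \cite[Theorem~3.9]{KWWY}, restricts to $\tY$.

\begin{thm}[\cite{LWW,Lu}]\label{thm:gr}
There is an isomorphism $\gr\tY\cong\oo(M)$ of graded Poisson algebras. The elements $x\in\kk$ and $b(y)$ have degrees $1$ and $2$. The differentials of their symbols at the base point are $x$ and $zy$.
\end{thm}

This is \cite[Theorem~A]{LWW}, up to exchanging left and right cosets. Its hypotheses are verified for all symmetric pairs in \cite[Theorem~A and Appendix~A]{Lu}.

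Drinfeld's relations are preserved by the automorphism $x\mapsto\theta x$, $J(x)\mapsto J(\theta x)$. They are also preserved by the anti-automorphism $x\mapsto-x$, $J(x)\mapsto J(x)$. The latter fixes $C_\kk$, and hence $[y,C_\kk]$. So $\tY$ has an automorphism $\theta$ and an anti-automorphism $\varepsilon$ with
\begin{equation}\label{eq:sym}
\theta(x)=x,\quad\theta(b(y))=-b(y),\qquad\varepsilon(x)=-x,\quad\varepsilon(b(y))=b(y).
\end{equation}

\subsection{An even presentation}
Let $\ff$ be the semidirect product of $\kk$ with the free Lie algebra on $\pp$. Write $\ff_r$ for the part involving $r$ letters from $\pp$. Since $[\pp,\pp]=\kk$ and $[\kk,\pp]=\pp$, the natural map $\ff\to\lf$ is surjective. Fix a graded $\kk$-equivariant linear section, and use it to regard $\lf$ as a subspace of $\ff$. By Hopf's formula, the kernel of $\ff\to\lf$ is generated as an ideal by a graded $\kk$-submodule
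\[
\mathcal R=\bigoplus_d\mathcal R_d\cong H_2(\lf_{>0}).
\]

Give $\ff_r$ degree $r+1$. By Theorem~\ref{thm:gr}, the map $\ff\to\tY$ induces an isomorphism $S(\lf)\cong\oo(M)$ of graded algebras. Symmetrisation gives a filtered $\kk$-linear isomorphism $\Sym\colon S(\lf)\to\tY$. By \eqref{eq:sym}, $\varepsilon$ acts on the image of $\ff_r$ by $(-1)^{r+1}$. It therefore acts on $\Sym S(\lf)_e$ by $(-1)^e$. Consequently the image in $\tY$ of $r\in\mathcal R_d$ has the form
\[
\sum_{j\geq0}\Sym q_j(r),\qquad q_j(r)\in S(\lf)_{d+1-2j}.
\]
The maps $q_j$ are $\kk$-equivariant. The polynomial $q_0(r)$ has no linear term, because $r$ maps to zero in $\lf$. Define
\begin{equation}\label{eq:rho}
\rho(r)=r-\sum_{j\geq0}\hbar^{2j}\Sym q_j(r).
\end{equation}

A \emph{pair} in an algebra with a Lie bracket consists of a Lie homomorphism $\iota$ from $\kk$ and a $\kk$-equivariant map $\beta$ from $\pp$. It extends to a Lie homomorphism from $\ff$, so \eqref{eq:rho} can be evaluated on it. We do this in three settings: Poisson algebras with $\hbar=0$, associative algebras with $\hbar=1$, and the algebra $\cA$ with the bracket $\{\,,\}$. In a filtered algebra we require $\iota$ and $\beta$ to land in $F_1$ and $F_2$.

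\begin{lem}\label{lem:pres}
Let $A^0$ and $A^1$ be a filtered Poisson deformation and a filtered quantisation. Filtered Poisson homomorphisms $\oo(M)\to A^0$, and filtered homomorphisms $\tY\to A^1$, correspond bijectively to pairs in $A^0$, respectively $A^1$, with $\rho(\mathcal R)=0$. If $d$ is odd, then $\rho(\mathcal R_d)=0$ on every pair with $\beta=0$.
\end{lem}

\begin{proof}
Let $Y'$ be the quotient of $U(\ff)$ by the ideal generated by $\rho(\mathcal R)$ at $\hbar=1$, filtered by degree. Let $\mathfrak m$ be the augmentation ideal of $\gr Y'$. Since $q_0(r)$ has no linear term, the surjection of Lie algebras $\ff\to\mathfrak m/\mathfrak m^2$ kills $\mathcal R$, and factors through $\lf$. So $\gr Y'$ is generated by $\lf$ as a commutative algebra. Comparing dimensions shows that the surjections $F_eY'\to F_e\tY$ are bijective. The same argument, with $S(\ff)$ in place of $U(\ff)$, presents the Poisson algebra $\oo(M)$. This proves the first assertion.

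The automorphism $\theta$ acts on $\ff_r$ by $(-1)^r$. If $d$ is odd and $r\in\mathcal R_d$, every monomial of $q_j(r)$ therefore has a factor in $\lf_{>0}$. This proves the second.
\end{proof}

\subsection{Weights of the relations}\label{sec:weights}
Fix a Cartan subalgebra $\mathfrak t\subset\kk$. By \cite[Chapter~8]{Kac}, $\lf_{>0}$ is the nilradical of a standard parabolic subalgebra in an affine Lie algebra, possibly twisted. The simple roots of degree $1$ in $z$ are called \emph{marked}. The others have degree $0$ and form a base for $\kk$. There is one marked root if $\kk$ is semisimple, and there are two otherwise. Write $(a_{ij})$ for the affine Cartan matrix.

Let $\alpha_i$ be marked. Its restriction $\mu$ to $\mathfrak t$ is a weight of $\pp$ of maximal length. Put $\gamma=\mu^\vee$, and let $c$ be the least positive integer such that $\langle\eta,\gamma\rangle\leq c$ for all roots $\eta$ of $\kk$. Every weight $\eta$ of $\pp$ has $\langle\eta,\gamma\rangle\leq2$. Kac's classification of involutions gives the following two facts.
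\begin{itemize}
\item We have $c=2$ for the pairs \eqref{eq:five}, where $\alpha_i$ is short. For all other pairs $\alpha_i$ is long and $c=1$. In particular $c=1$ when there are two marked roots.
\item If $j$ is an unmarked neighbour of $i$, then $a_{ij}\in\{-1,-2\}$. The value $-2$ occurs only for
\begin{equation}\label{eq:two}
(\so_{n+1},\so_n)\ \ (n\geq4),\qquad(\spp_{2n},\spp_2\oplus\spp_{2n-2})\ \ (n\geq3).
\end{equation}
\end{itemize}

By \cite{GL}, each irreducible summand of $H_2(\lf_{>0})$ has an extremal weight $(1-a_{ij})\alpha_i+\alpha_j$. Here $i$ is marked, and $j\neq i$ is either marked or a neighbour of $i$. If $\nu$ is the restriction of this weight to $\mathfrak t$, then $\langle\nu,\gamma\rangle=2-a_{ij}$. So a summand of $\mathcal R_d$ is of one of three kinds:
\begin{equation}\label{eq:table}
\begin{array}{c|c|c|c|c}
&j&d&\langle\nu,\gamma\rangle&c\\ \hline
\text{(a)}&\text{marked}&2-a_{ij}&d&1\\
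\text{(b)}&\text{unmarked},\ a_{ij}=-1&2&3&\leq2\\
\text{(c)}&\text{unmarked},\ a_{ij}=-2&3&4&2
\end{array}
\end{equation}

\section{Functions of low degree}

In this section $X$ is a conical symplectic singularity and $\varphi\colon X\to M$ is a finite graded Poisson morphism. Then $\kk$ acts on each finite-dimensional space $\oo(X)_e$. We say that an irreducible $\kk$-module \emph{occurs} in a module if it is a composition factor.

\subsection{A weight estimate}

\begin{lem}\label{lem:bound}
Every weight $\nu$ of $\oo(X)_e$ satisfies $\langle\nu,\gamma\rangle\leq ce$. Hence a summand of $\mathcal R_d$ of kind \emph{(a)} or \emph{(b)} does not occur in degrees at most $d-1$. A summand of kind \emph{(c)} does not occur in degrees less than $d-1=2$.
\end{lem}

\begin{proof}
The weights of $\lf_0$ pair with $\gamma$ to at most $c$, and for $r\geq1$ those of $\lf_r$ pair to at most $2\leq c(r+1)$. So the estimate holds in $\oo(M)\cong S(\lf)$.

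Let $a\in\oo(X)_e$ be a nonzero vector of weight $\nu$. It satisfies an equation $a^n+\sum_jp_ja^{n-j}=0$ with $p_j\in\oo(M)$. Taking components, we may assume that $p_j$ has degree $je$ and weight $j\nu$. As $\oo(X)$ is a domain, some $p_j$ is nonzero. This gives the estimate, and the rest follows from \eqref{eq:table}.
\end{proof}

\subsection{Two families of rank one}
Summands of kind (c) can occur in degree $2$. This happens when $X$ is the closure of the minimal nilpotent orbit of $\g$, which covers an orbit closure in $\kk$; these are shared orbits in the sense of \cite{BK}. We show that an occurrence forces $\varphi$ to be of a special form.

\begin{lem}\label{lem:rankone}
If a summand of kind \emph{(c)} occurs in $\oo(X)_2$, then the symbols of $b(\pp)$ vanish on $X$.
\end{lem}

\begin{proof}
The pair is one of \eqref{eq:two}, so $\kk$ is semisimple. Choose positive roots for $\kk$ so that $\mu$ is the highest weight of $\pp$. There are strongly orthogonal roots $\alpha,\delta$ of $\kk$ with $\alpha+\delta=2\mu$, such that the summand has highest weight $\nu=\mu+\delta$. In standard coordinates
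\[
(\mu,\alpha,\delta)=(e_1,\,e_1-e_2,\,e_1+e_2)\quad\text{or}\quad(e_0+e_1,\,2e_0,\,2e_1).
\]
For $\kk=\so_4$ there is a second summand, obtained by exchanging $\alpha$ and $\delta$. Write $x_\eta$ and $b_\eta$ for the symbols of weight vectors in $\kk$ and $b(\pp)$, and also for their pullbacks to $X$.

\emph{Step 1: a square root.}
Let $\mathfrak u\subset\kk$ be spanned by the $x_\eta$ with $\langle\eta,\gamma\rangle=2$. A weight vector in $\oo(M)$ which attains equality in Lemma~\ref{lem:bound} lies in $S(\mathfrak u)$. For $\kk=\so_n$ with $n\geq5$, the space $\mathfrak u$ is the vector representation of $\so_{n-2}$. The highest weight vectors in $S(\mathfrak u)$ then form the algebra $\C[x_\delta,q]$, where $q=x_\alpha x_\delta+\cdots$ is the invariant quadric. In the other cases $\mathfrak u$ is spanned by $x_\alpha$ and $x_\delta$, and we put $q=x_\alpha x_\delta$.

In every case $q$ has weight $2\mu$. A highest weight vector in $\oo(M)_{2j}$ of weight $j\nu$ is a multiple of $(x_\delta^2q)^{j/2}$ for even $j$, and is zero for odd $j$.

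Let $a\neq0$ be a highest weight vector of weight $\nu$ in $\oo(X)_2$. Finiteness is preserved by taking invariants of a maximal unipotent subgroup, by the transfer principle \cite{Gr}. So $a$ satisfies a homogeneous integral equation whose coefficients are highest weight vectors of $\oo(M)$. Factoring this equation and rescaling $a$, we get $a^2=x_\delta^2q$. In particular $x_\delta$ and $q$ are nonzero on $X$. So is $x_\alpha$, since either it divides $q$ or $\kk$ is simple. By normality $y=a/x_\delta$ is regular. It is a highest weight vector of weight $\mu$ and degree $1$, with $y^2=q$.

\emph{Step 2: $x_\alpha$ and $x_\delta$ do not vanish on a common divisor.}
Suppose that both vanish on a prime divisor $E$. The group $\mathrm{SL}_2$ of the root $\delta$ fixes $x_\alpha$, and so preserves $E$. Hence every element of its Lie algebra vanishes on $E$ as a function. At a general point of $E$ the Hamiltonian vector fields of these functions lie in a single line. The general orbits in $E$ thus have dimension at most $1$. They are points, because $X$ is affine.

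The fixed locus of a reductive group in a symplectic manifold has even codimension. So this $\mathrm{SL}_2$ acts trivially on $X$, and $x_\delta=0$ on $X$. This is a contradiction.

\emph{Step 3: a central function.}
The only weight of $\pp$ pairing to $2$ with $\gamma$ is $\mu$. Hence $b_{\mu-\alpha}$ commutes with all root vectors in $\mathfrak u$ except $x_\alpha$, and $\{b_{\mu-\alpha},q\}$ is a nonzero multiple of $x_\delta b_\mu$. Likewise $\{b_{\mu-\delta},q\}$ is a nonzero multiple of $x_\alpha b_\mu$. Both brackets are divisible by $y$, since $q=y^2$. By Step 2 and normality, $w=b_\mu/y$ is regular.

The function $w$ has degree $1$ and is a highest weight vector of weight zero, so it commutes with $\kk$. It therefore commutes with $q$, with $y$, and with the $\kk$-module generated by $y$. As $b_\mu=wy$, it commutes with the symbols of $b(\pp)$. These symbols and $\kk$ generate $\oo(M)$ as a Poisson algebra. So the derivation $\{w,-\}$ kills $\varphi^*\oo(M)$, and hence its finite extension $\oo(X)$. Since $X$ is generically symplectic, $w$ is constant, and so $w=0$. Thus $b_\mu=0$ on $X$, and $b_\mu$ generates the $\kk$-module of symbols of $b(\pp)$.
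\end{proof}

\section{Quantisations}

\subsection{Poisson lifts and quantum lifts}
Keep $X$ and $\varphi$ as in the previous section, and fix $t\in\PP/W$. A \emph{Poisson lift} is a filtered Poisson homomorphism $\oo(M)\to A^0_t$ with associated graded map $\varphi^*$. A \emph{quantum lift} is a filtered homomorphism $\tY\to A^1_t$ with the same property.

\begin{thm}\label{thm:lift}
There is a canonical $U$-equivariant bijection between Poisson lifts and quantum lifts.
\end{thm}

\begin{proof}
Let $L$ be the set of pairs $\iota\colon\kk\to\cA^+_1$, $\beta\colon\pp\to\cA^+_2$ which reduce modulo $(s^{1/m},\hbar)$ to the pair defined by $\varphi^*$. For $i=0,1$ let $L^i$ be the analogous set of pairs in $A^i_t$.

The specialisation map $L\to L^i$ is bijective. Indeed, by Lemma~\ref{lem:plus} we have $\cA_1^+\cong F_1A^i_t$ as Lie algebras, so $\iota$ lifts uniquely. The $\kk$-module $\cA^+_2$ is an extension of $F_2A^i_t$ by the trivial module $\C\kappa_i$. Since $\kk$ is reductive and $\pp$ is semisimple without trivial summands, $\operatorname{Hom}_\kk(\pp,\C)$ and $\operatorname{Ext}^1_\kk(\pp,\C)$ vanish. So $\beta$ lifts uniquely too.

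Only even powers of $\hbar$ appear in \eqref{eq:rho}. A pair in $L$ therefore gives $\kk$-equivariant maps
\[
\rho\colon\mathcal R_d\to\cA^+_{d+1}.
\]
By Lemmas~\ref{lem:plus} and~\ref{lem:pres}, the pair defines a Poisson lift exactly when $\rho\equiv0$ modulo $\kappa_0$. It defines a quantum lift exactly when $\rho\equiv0$ modulo $\kappa_1$. It is enough to show that each of these conditions implies $\rho=0$.

Suppose that $\rho=\kappa_i\rho'$, and let $V$ be an irreducible summand of $\mathcal R_d$. Then $\rho'\colon V\to\cA^+_{d-1}$ is equivariant. The powers of the ideal $(s^{1/m},\hbar^2)$ give a finite filtration of the $\kk$-module $\cA^+_{d-1}$. Its quotients are sums of modules $\oo(X)_e$ with $e\leq d-1$. If $V$ occurs in none of these, then $\rho'(V)=0$.

Otherwise, by Lemma~\ref{lem:bound}, $V$ is of kind (c), we have $d=3$, and $V$ occurs in $\oo(X)_2$. By Lemma~\ref{lem:rankone}, $\beta$ vanishes modulo $(s^{1/m},\hbar)$. Its reduction modulo $s^{1/m}$ then takes values in $\C\hbar^2$, and is zero by equivariance. The last assertion of Lemma~\ref{lem:pres} gives $\rho(V)\equiv0$ modulo $s^{1/m}$. As $\kappa_i$ is not a zero divisor modulo $s^{1/m}$, we get
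\[
\rho'(V)\subset s^{1/m}\cA^+_{2-1/m}.
\]
By Lemma~\ref{lem:bound}, $V$ does not occur in this module. So $\rho'(V)=0$ in this case also.

Both sets of lifts are now identified with the set of pairs in $L$ for which $\rho=0$. These identifications commute with $U$.
\end{proof}

\subsection{The kernels}

\begin{pro}\label{pro:ideal}
Let $(A,\Phi)$ be a Dixmier algebra, with $\gr\Phi=\varphi^*$ for $\varphi\colon X\to M$. Put $I=\ker\Phi$.
\begin{enumerate}
\item The image $\varphi(X)$ is the closure of a conical leaf $S$. The algebra $\gr(\tY/I)$ is finitely generated. It is supported on $\overline S$, with multiplicity at most $\deg(X\to\overline S)$.
\item The ideal $I$ is completely prime and primitive.
\item If $X\to\overline S$ is birational, then $\Spec\gr(\tY/I)$ is reduced along $S$, and $I$ determines $(A,\Phi)$.
\end{enumerate}
\end{pro}

\begin{proof}
(1) The morphism $\varphi$ is a leaf cover with conical image, so the first claim follows from Theorem~\ref{thmA}. Put $C=\Phi(\tY)$. For $n\in\frac1m\Z_{\geq0}$ define a filtration $\Gamma^n$ on $C$ by
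\[
\Gamma^n_e=F_eA\cap\Phi(F_{e+n}\tY).
\]
Then $\Gamma^0$ is the quotient filtration. Let $E^n\subset\oo(X)$ be spanned by the images of the $\Gamma^n_e$ in $\gr_eA$. These form an increasing chain of $\oo(M)$-submodules of a Noetherian module. The chain stabilises at some $E=E^{n_0}$, and induction on $e$ gives $\Gamma^{n_0}_e=F_eA\cap C$. So $E$ is the associated graded algebra of the filtration induced from $A$, and
\[
\oo(\overline S)\subset E\subset\oo(X).
\]

We have $\Gamma^n_e\subset\Gamma^{n+1/m}_e\subset\Gamma^n_{e+1/m}$. The associated graded modules of $\Gamma^n$ and $\Gamma^{n+1/m}$ are therefore extensions of the same two $\oo(M)$-modules, in opposite orders. By descending induction on $n$, the module $\gr(\tY/I)$ is Noetherian and has the same support and multiplicity as $E$. This proves (1).

(2) The algebra $A$ is a domain, so $I$ is completely prime. The Poisson algebra $E$ is finitely generated. Each irreducible Poisson subvariety of $\Spec E$ is finite over the closure of a conical leaf, and so is generically symplectic. Hence $\Spec E$ has finitely many symplectic leaves. By Losev's theorem \cite[Appendix~A]{ESc}, every prime ideal is primitive in a filtered algebra with such an associated graded algebra. Apply this to the zero ideal of $C$.

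(3) By (1), $\gr(\tY/I)$ is generically reduced. Its nilradical is a Poisson ideal, whose support is therefore a proper closed Poisson subset of $\overline S$. This subset misses $S$. So $\gr(\tY/I)\to\oo(X)$ is an isomorphism over $S$, and $\Phi$ identifies the microlocalisations of $\tY/I$ and $A$ on $S$.

Let $A'$ be the algebra of sections over $S$ of this sheaf of filtered algebras. Then $\gr A'\subset\oo(S)=\oo(X)$, by Lemma~\ref{lem:conical}. The natural map $A\to A'$ is thus a filtered isomorphism. But $A'$ and the map $\tY\to A'$ depend only on $I$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thmB}]
By Theorem~\ref{thmA}, a leaf cover determines a pair $(X,\varphi)$, a filtered Poisson deformation of $X$, and a Poisson lift.

Conversely, take any such data and let $N$ be the spectrum of the deformation. Then $N$ is normal and irreducible, because $X$ is. It is generically symplectic, because this is an open condition in the Rees family. It is finite over $M$, because $X$ is. So $N$ is a leaf cover, and the uniqueness in Theorem~\ref{thmA} recovers the given filtration.

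Fix $(X,\varphi)$. By Theorem~\ref{thm:NL} and Lemma~\ref{lem:plus}, the isomorphism classes of deformations with a Poisson lift are classified by a point $t\in\PP/W$ and a $U$-orbit of Poisson lifts to $A^0_t$. The same holds for quantisations and quantum lifts to $A^1_t$. Theorem~\ref{thm:lift} matches the two sets of classes, functorially in $(X,\varphi)$. This gives the bijection, and assertions (1)--(3) follow from Proposition~\ref{pro:ideal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
(1) By Lemma~\ref{lem:conical}, the filtration of Theorem~\ref{thmA} on $\oo(X)$ comes from its grading. So $\gr\Phi_X=\varphi^*$, and Proposition~\ref{pro:ideal} gives the first claim. If $\overline S$ is normal then $\gr\Phi_X$ is surjective. Hence $\Phi_X$ is surjective on each filtered piece, and $\gr\tY^S=\oo(\overline S)$.

(2) Here $c=1$, all relations are of kind (b), and the grading of $\oo(X)$ is integral. Let $A$ be a quantisation of $X$. The Lie algebra $F_1A$ is a central extension of $\oo(X)_1$. As $\kk$ is semisimple, there is a unique lift $\iota$.

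A lift $\beta\colon\pp\to F_2A$ exists by complete reducibility. It is unique, because $\langle\mu,\gamma\rangle=2$ and so $\pp$ does not occur in $F_1A$, by Lemma~\ref{lem:bound}. Since $\varphi$ is Poisson, $\rho(\mathcal R_2)\subset F_2A$. Each summand of $\mathcal R_2$ has a weight $\nu$ with $\langle\nu,\gamma\rangle=3$, and so does not occur in $F_2A$. Thus $\rho=0$, and there is exactly one quantum lift by Lemma~\ref{lem:pres}.

The kernels are distinct by Proposition~\ref{pro:ideal}(3), and the argument for (1) applies to each of them. Finally, suppose that $\overline S$ is normal and that $\gr I$ is its ideal. Then $\tY/I$ is a quantisation of $X=\overline S$, and the quotient map is its quantum lift.
\end{proof}

\end{document}
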